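\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Borel}{\mathcal{B}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\sI}{\mathrm{I}}
\newcommand{\rh}{h^{\mathrm{Rok}}}

\begin{document}

\title{Markov generators for actions of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

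\begin{abstract}
We determine which free ergodic {\pmp} actions of a countable group containing a non-abelian free group are isomorphic to finite-state Markov random fields: they are exactly the actions of finite Rokhlin entropy, and $k$ states suffice when the Rokhlin entropy is less than $\log(k)$. The same holds for actions of positive Rokhlin entropy of every non-amenable group, and it fails for every infinite amenable group. We also extend to all countably infinite groups the Ornstein--Weiss theorem on bilaterally deterministic generators.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countably infinite group and let $G \acts (X, \mu)$ be a probability-measure-preserving ({\pmp}) action on a standard probability space. We view a countable Borel partition $\alpha$ of $X$ as a function on $X$, so that it defines a stationary random field $(\alpha(g \cdot x))_{g \in G}$. For $K \subseteq G$ let $\alpha^K$ be the $\sigma$-algebra generated by the functions $x \mapsto \alpha(g \cdot x)$, $g \in K$. The partition is a \emph{generator} if $\alpha^G = \Borel(X)$ modulo null sets, in which case the action is isomorphic to the shift on this field. The \emph{Rokhlin entropy} $\rh_G(X, \mu)$ of an ergodic action is the infimum of the Shannon entropy $\sH(\alpha)$ over all generators.

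A finite partition $\alpha$ is \emph{Markov} if there is a finite \emph{window} $W \subseteq G$ such that, for every finite $K \subseteq G$, the conditional distribution of $\alpha^K$ given $\alpha^{G \setminus K}$ equals its conditional distribution given $\alpha^{WK \setminus K}$. In other words, the associated field is a Markov random field of finite range. The realization problem for Markov random fields asks which actions have a Markov generator. Without the Markov condition entropy is the only obstruction, by a theorem due to Krieger \cite{Kr70} for $\Z$ and to Seward in general.

\begin{thm*}[Seward \cite{S19}, 2019]
If $G \acts (X, \mu)$ is ergodic, $\mu$ is non-atomic, and $\rh_G(X, \mu) < \log(k)$, then there is a generator with $k$ classes.
\end{thm*}

For $G = \Z$ the Markov condition is very restrictive. Stationary finite-state Markov random fields on $\Z$ are, after passing to blocks, Markov chains \cite{CHMMP}, and so Ornstein theory solves the problem.

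\begin{thm*}[Friedman--Ornstein \cite{FO70}, 1970; Adler--Shields--Smorodinsky \cite{ASS72}, 1972]
An ergodic action of $\Z$ has a Markov generator if and only if it is the direct product of a finite rotation and a Bernoulli shift of finite entropy.
\end{thm*}

Beyond $\Z$ the subject has been driven by examples. Over $\Z^2$, Ledrappier \cite{Le78} found a mixing Markov random field of zero entropy, and Hoffman \cite{Ho99} found one which is K but not Bernoulli. Over free groups, attention has centered on tree-indexed Markov chains, which satisfy a stronger, global Markov property and which already include mixing actions that are not Bernoulli; see Bowen \cite{B10,B20}. We know of no earlier solution of the realization problem for any non-amenable group.

Our main theorem solves it for the free ergodic actions of every group containing the rank two free group $\FF_2$. The answer is opposite to the one for $\Z$: the Markov property imposes no restriction at all. (A more precise statement is Theorem \ref{THM MAIN}.)

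\begin{thm} \label{INTRO MARKOV}
Let $G \acts (X, \mu)$ be a free ergodic {\pmp} action. Assume either that $G$ contains $\FF_2$, or that $G$ is non-amenable and $\rh_G(X, \mu) > 0$. If $\rh_G(X, \mu) < \log(k)$, then there are a generator $\alpha$ with at most $k$ classes and a finite set $W \subseteq G$ such that
\begin{equation} \label{EQN BD}
\alpha^K \subseteq \alpha^{WK \setminus K} \qquad \text{for every finite } K \subseteq G.
\end{equation}
In particular, the action is isomorphic to a Markov random field with $k$ states.
\end{thm}

The constant $\log(k)$ cannot be improved, since any generator with $k$ classes forces $\rh_G(X, \mu) \leq \log(k)$. Condition (\ref{EQN BD}) says that the configuration on a finite set is a function of the configuration on its boundary, so our fields obey hard constraints. This cannot be avoided in general. Suppose that some sequence $g_n \rightarrow \infty$ acts by transformations tending weakly to the identity, as happens for the translation action of a dense free subgroup of a compact group. Then every generator satisfies $\alpha^{G \setminus K} = \Borel(X)$ for all finite $K$, and hence every Markov generator satisfies (\ref{EQN BD}).

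If the number of states is allowed to grow, one can instead control the entropy or the window.

\begin{cor} \label{INTRO COR}
Let $G \acts (X, \mu)$ satisfy the hypotheses of Theorem \ref{INTRO MARKOV} for some $k$.
\begin{enumerate}
\item[\rm (i)] $\rh_G(X, \mu) = \inf \{ \sH(\alpha) : \alpha \text{ is a Markov generator} \}$.
\item[\rm (ii)] If $G$ is generated by a finite symmetric set $S$, then the action is isomorphic to a finite-state nearest-neighbor Markov random field on the Cayley graph of $(G, S)$.
\end{enumerate}
\end{cor}

Non-amenability is exactly what is needed.

\begin{thm} \label{INTRO AMEN}
If $G$ is a countably infinite amenable group, then for every $0 \leq h < \infty$ there is a free ergodic {\pmp} action of $G$ of entropy $h$ which has no Markov generator. Consequently, a countably infinite group is non-amenable if and only if all of its free ergodic actions of positive finite Rokhlin entropy have Markov generators.
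\end{thm}

If one asks only that the configuration on a finite set be determined by the configuration on its whole complement, then amenability plays no role. The \emph{tail} of $\alpha$ is $\bigcap_K \alpha^{G \setminus K}$, where $K$ ranges over the finite subsets of $G$. Ornstein and Weiss \cite{OW75} proved in 1975 that every ergodic action of $\Z$ of finite entropy has a finite generator whose tail is all of $\Borel(X)$. We obtain this for all groups, with the optimal bound on the number of classes.

\begin{thm} \label{INTRO TAIL}
Let $G$ be any countably infinite group and let $G \acts (X, \mu)$ be a free ergodic {\pmp} action. If $\rh_G(X, \mu) < \log(k)$, then there is a generator with at most $k$ classes whose tail is $\Borel(X)$.
\end{thm}

One non-amenable case of the realization problem is left open: actions of zero Rokhlin entropy of non-amenable groups which do not contain $\FF_2$. Our proof needs a free action of $\FF_2$ inside the orbit equivalence relation, and according to the recent preprint \cite{TF26} a non-hyperfinite equivalence relation need not contain one.

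Our construction rests on the fact that a tree carries no non-zero flow of finite support. The same kind of rigidity underlies the example in Lyons \cite{Ly17} of a factor of i.i.d.\ on a tree with full tail. We produce flows by summing along one-ended subforests, as Angel, Ray, and Spinka do for even subgraphs \cite{ARS24}. We also use a linear map which lowers the information rate and yet is injective on finitely supported configurations. Such maps go back to the example of Ornstein and Weiss \cite{OW87}, and Bartholdi and Kielak \cite{Ba19} constructed them over all non-amenable groups. The difficulty in Theorem \ref{INTRO MARKOV} is that the forest carrying the flow is itself random. It must be described by the field, within a bounded distance and in a negligible fraction of the available space, and this description must in turn be determined by its boundary values.

\subsection*{Outline}
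Section \ref{SECT PRELIM} fixes terminology and states the general form of the main theorem. In Section \ref{SECT FOREST} we find forests whose vertices are widely spaced but whose edges have short descriptions. In Section \ref{SECT FLOW} we use a flow to protect a labeled forest against finite changes. Section \ref{SECT SPACE} shows how to reserve space for this flow without losing the generating property. Theorem \ref{INTRO MARKOV} is proved in Section \ref{SECT MAIN}, Theorem \ref{INTRO TAIL} in Section \ref{SECT TAIL}, and Theorem \ref{INTRO AMEN} in Section \ref{SECT AMEN}.

\section{Preliminaries} \label{SECT PRELIM}

All sets and functions are Borel, and we discard invariant null sets without comment. In particular, free actions are taken to be free everywhere. We write $\salg_G(\cdot)$ for the invariant $\sigma$-algebra generated by a family of sets or functions. An invariant $\sigma$-algebra is \emph{free} if the corresponding factor action is free. As $G$ is infinite, such a $\sigma$-algebra is non-atomic. Recall that countably many Borel functions generate $\Borel(X)$ modulo null sets if and only if they separate the points of a conull set. We write $\Z_k = \Z / k \Z$.

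Let $\alpha$ and $\beta$ be finite-valued functions on $X$. We say that $\beta$ is a \emph{local function} of $\alpha$ if $\beta$ is $\alpha^U$-measurable for some finite $U \subseteq G$. Given $x, x' \in X$, we say that $\alpha$ \emph{agrees on} $K \subseteq G$ if $\alpha(g \cdot x) = \alpha(g \cdot x')$ for all $g \in K$.

\begin{defn}
A finite-valued function $\alpha$ is \emph{boundary-determined} with finite window $W \subseteq G$ if the following holds for all $x, x'$ in some conull set and all finite $K \subseteq G$: if $\alpha$ agrees on $WK \setminus K$, then $\alpha$ agrees on $K$.
\end{defn}

This is equivalent to (\ref{EQN BD}). It implies that $\alpha$ is Markov, and it persists when $W$ is enlarged.

We will use the following results of Kechris, Solecki, and Todorcevic \cite{KST99}. A Borel graph with degrees at most $\Delta < \infty$ has a Borel maximal independent set, a Borel proper vertex coloring with $\Delta + 1$ colors, and therefore a Borel proper edge coloring with $2 \Delta$ colors. We will also use the relative form of Seward's theorem. For an invariant $\sigma$-algebra $\cF$, the relative Rokhlin entropy $\rh_G(X, \mu | \cF)$ is the infimum of $\sH(\gamma | \cF)$ over countable partitions $\gamma$ with $\salg_G(\gamma) \vee \cF = \Borel(X)$.

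\begin{thm}[{\cite[Corollary 1.2]{S19}}] \label{THM SEWARD}
Let $G \acts (X, \mu)$ be an ergodic {\pmp} action, possibly non-free, with $\mu$ non-atomic. If $\rh_G(X, \mu | \cF) < \log(k)$, then some $\alpha : X \rightarrow \Z_k$ satisfies $\salg_G(\alpha) \vee \cF = \Borel(X)$.
\end{thm}

Say that $G \acts (X, \mu)$ \emph{contains a free action of $\FF_2$} if there is a free Borel action of $\FF_2$ on a conull subset of $X$ whose orbits are contained in $G$-orbits. Here is the general form of our main theorem.

\begin{thm} \label{THM MAIN}
Let $G \acts (X, \mu)$ be a free ergodic {\pmp} action which contains a free action of $\FF_2$. If $0 < r \leq 1$ and $\rh_G(X, \mu) < r \cdot \log(k)$, then there is a boundary-determined generator $\alpha : X \rightarrow \Z_k$ with $\mu(\{\alpha \neq 0\}) \leq r$.
\end{thm}

\section{Sparse forests} \label{SECT FOREST}

Fix a free {\pmp} action $G \acts (X, \mu)$. By a \emph{forest} we mean an acyclic Borel graph $\cT$ on a set $V \subseteq X$ of positive measure for which there is a finite symmetric set $L \subseteq G$, containing $1_G$, such that all neighbors of each $v \in V$ lie in $L \cdot v$. We call $L$ a \emph{range} of $\cT$. The \emph{edge measure} of $\cT$ is $\frac{1}{2} \int_V \deg(v) \, d \mu(v)$. Since $\mu$ is invariant, the edge measure can be computed by assigning each edge to any point of its orbit, in a Borel way, and integrating the number of edges assigned to a point.

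\begin{lem} \label{LEM CORE}
If a forest on $V$ has edge measure greater than $(d - 1) \mu(V)$, then its restriction to some set of positive measure has all degrees at least $d$.
\end{lem}

\begin{proof}
Set $V_0 = V$ and let $V_{i+1}$ consist of the points of $V_i$ having at least $d$ neighbors in $V_i$. Passing from $V_i$ to $V_{i+1}$ lowers the edge measure by at most $(d-1) \mu(V_i \setminus V_{i+1})$. Hence the restriction to $\bigcap_i V_i$ has positive edge measure. By local finiteness its degrees are at least $d$.
\end{proof}

\begin{lem} \label{LEM CELLS}
Let $\cT$ be a forest on $V$ with all degrees at least $3$, and let $\ell \geq 1$. There is a Borel equivalence relation on $V$ whose classes, called \emph{cells}, are connected, together with a Borel choice of a \emph{root} in each cell, such that every cell $P$ lies within $\cT$-distance $2 \ell$ of its root, has at least $2^\ell$ vertices, and is joined to other cells by at least $|P|$ edges.
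\end{lem}

\begin{proof}
Let the roots form a maximal Borel set with pairwise distances greater than $2 \ell$. Assign each vertex to the closest root, breaking ties by a Borel linear order on $X$. Suppose that $v$ is assigned to $t \neq v$ and that $u$ follows $v$ on the path to $t$. Then $t$ is a closest root to $u$, and every closest root to $u$ is a closest root to $v$. So $u$ is assigned to $t$, and cells are connected. A cell contains the ball of radius $\ell$ about its root, which has at least $2^\ell$ vertices. Finally, at least $3|P| - 2(|P| - 1)$ edges leave $P$.
\end{proof}

An edge joining two different cells will be called \emph{external}. Contracting every cell to a point leaves an acyclic graph, without multiple edges, whose edges are the external edges.

The point of the next proposition is the polynomial bound on the range. It allows the neighbors of a vertex to be listed in $O(\log m)$ bits.

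\begin{prop} \label{PROP FOREST}
Suppose that $G \acts (X, \mu)$ contains a free action of $\FF_2$. There is a constant $C$ with the following property. For every $m \geq 4$ and every partition $X = X_1 \cup \cdots \cup X_m$, there is a forest such that
\begin{enumerate}
\item[\rm (i)] its vertex set is contained in a single $X_i$;
\item[\rm (ii)] its degrees are at least $4$, and it has a Borel proper edge coloring with $48$ colors;
\item[\rm (iii)] it has a range $L$ with $|L| \leq m^C$.
\end{enumerate}
\end{prop}

\begin{proof}
A free subgroup of $\FF_2$ of rank three gives a $6$-regular acyclic Borel graph on $X$. Keep only the edges $\{x, s \cdot x\}$ with $s$ in a finite symmetric set $L_0 \ni 1_G$, chosen so large that the remaining edge measure exceeds $2$. Lemma \ref{LEM CORE} now gives a forest $\cT_0$ with range $L_0$ and with degrees between $3$ and $6$. This forest does not depend on $m$.

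We first raise the degrees. Set $d = 3m$ and $\ell = \lceil \log_2 d \rceil$, and apply Lemma \ref{LEM CELLS} to $\cT_0$. A cell $P$ has at least $d$ and at most $6|P|$ external edges. Divide these into groups whose sizes lie in $[d, 2d)$. There are at most $6|P| / d \leq |P|$ groups, so we can represent the groups by distinct vertices of $P$. All of this can be done in a Borel way, since cells are finite. Let $V_1$ be the set of representatives. Each external edge belongs to one group at either end, and we replace it by an edge between the two representatives. The resulting graph $\cT_1$ on $V_1$ has degrees in $[d, 2d)$. It is acyclic, because a cycle would project to a closed walk without repeated edges in the contraction of $\cT_0$. Neighbors in $\cT_1$ are at $\cT_0$-distance at most $8 \ell + 1$.

Next we confine the edges to the sets $X_i$. For each $v \in V_1$, form as many disjoint pairs of $\cT_1$-neighbors of $v$ as possible, subject to the two members of a pair lying in the same $X_i$. At most $m$ neighbors are left over, so there are at least $m$ pairs. Let $\cT_2$ be the graph on $V_1$ whose edges are all of these pairs. An edge of $\cT_2$ has a unique midpoint in $\cT_1$. Thus $\cT_2$ has edge measure at least $m \cdot \mu(V_1)$, and its degrees are less than $6m$. Two edges of $\cT_2$ with a common endpoint have different midpoints. A cycle in $\cT_2$ would therefore give a closed non-backtracking walk in $\cT_1$, so $\cT_2$ is a forest.

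Properly color the edges of $\cT_2$ with $12 m$ colors, and keep the $48$ color classes of largest measure. The remaining edge measure is at least $4 \mu(V_1)$. Every edge lies within one $X_i$, so there is $i$ for which the edges within $X_i$ have measure at least $4 \mu(V_1 \cap X_i) > 0$. Lemma \ref{LEM CORE} gives a forest satisfying (i) and (ii). It has range $L_0^{16 \ell + 2}$, and $\ell \leq 3 \log_2 m$. This gives (iii).
\end{proof}

\section{Flows on forests} \label{SECT FLOW}

We continue to work with a free {\pmp} action. Let $A$ be a finite abelian group of exponent $2$. A \emph{flow} on a forest is an $A$-valued function on its edges whose values sum to $0$ at every vertex. We obtain Borel flows from the following theorem.

\begin{thm}[Conley--Marks--Tucker-Drob {\cite[Theorem 1.5]{CMT16}}] \label{THM CMT}
Let $\cT$ be a locally finite acyclic Borel graph on a standard probability space, none of whose components has exactly $0$ or $2$ ends. Then on a conull union of components there is a Borel map $p$, sending each vertex to one of its neighbors, for which there is no infinite sequence $v_0, v_1, \ldots$ with $p(v_{i+1}) = v_i$.
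\end{thm}

\begin{lem} \label{LEM FLOW}
Let $\cT$ be a forest with all degrees at least $4$, and let $E$ be a Borel set of pairwise disjoint edges. Every Borel function $E \rightarrow A$ extends to a Borel flow on $\cT$.
\end{lem}

\begin{proof}
The graph $\cT \setminus E$ has degrees at least $3$, so Theorem \ref{THM CMT} applies to it and gives a map $p$. This map has no periodic points, and so the edges $\{v, p(v)\}$ are distinct for distinct $v$. By K\H{o}nig's lemma, each vertex has finitely many preimages under all iterates of $p$ together. Give the value $0$ to each edge which is neither in $E$ nor of the form $\{v, p(v)\}$. Then, by induction on the number of iterated preimages of $v$, give $\{v, p(v)\}$ the sum of the values of the other edges at $v$.
\end{proof}

In the proposition below, the forests seen from the two points being compared are not assumed to coincide. The flow carries a description of the forest, and this is what forces them to coincide.

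\begin{prop} \label{PROP RECORD}
Let $\cT$ be a forest on $V$ with range $L$, with all degrees at least $4$, and with a Borel proper edge coloring by $48$ colors. Let $\psi : V \rightarrow B$ be a function into a finite set. Then there are a set $\Sigma$ with
$$|\Sigma| \leq \Big( 2 |B| (|L| + 1)^{48} \Big)^{1 + 48^2}$$
and a function $\omega : X \rightarrow \Sigma \cup \{*\}$, equal to $*$ precisely on $X \setminus V$, such that $\omega(v)$ determines $\psi(v)$ for $v \in V$ and $\omega$ is boundary-determined with window $L$.
\end{prop}

\begin{proof}
The \emph{table} of $v \in V$ lists, for each color $j$, the element $s \in L$ such that $\{v, s \cdot v\}$ is an edge of color $j$, or else says that there is none. Embed the set of pairs consisting of a table and an element of $B$ into an abelian group $A$ of exponent $2$ with $|A| \leq 2 |B| (|L| + 1)^{48}$. Let $a(v) \in A$ represent the table of $v$ together with $\psi(v)$.

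By Lemma \ref{LEM FLOW}, for each color $j$ there is an $A$-valued flow $f_j$ with
\begin{equation} \label{EQN EDGE}
f_j(\{v, w\}) = a(v) + a(w) \qquad \text{whenever } \{v, w\} \text{ has color } j.
\end{equation}
Then $f = (f_j)_j$ is a flow with values in $A^{48}$. For $v \in V$, let $\omega(v)$ consist of $a(v)$ and, for each color, the value of $f$ on the edge of that color at $v$ (or $0$ if there is no such edge). So we may take $\Sigma = A^{1 + 48^2}$.

Fix $x, x' \in X$ and a finite $K \subseteq G$ such that $\omega$ agrees on $LK \setminus K$. Let $K_0$ be the set of $g \in K$ with $\omega(g \cdot x) \neq \omega(g \cdot x')$, and suppose that it is non-empty. After possibly exchanging $x$ and $x'$, the finite set $V \cap K_0 \cdot x$ is non-empty. Since $\cT$ is acyclic, this set contains a point $v = g \cdot x$ having at most one neighbor in $K_0 \cdot x$. Set $v' = g \cdot x'$.

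Consider a neighbor $w = s \cdot v$ of $v$ lying outside $K_0 \cdot x$. There is at least one. Let $j$ be the color of $\{v, w\}$ and set $w' = s \cdot v'$. Since $sg \in LK \setminus K_0$, we have $\omega(w') = \omega(w)$. The table of $w'$ then shows that $\{v', w'\}$ is an edge of color $j$. Moreover $f(\{v', w'\}) = f(\{v, w\})$ and $a(w') = a(w)$. By (\ref{EQN EDGE}), $a(v') = a(v)$.

So $v$ and $v'$ have the same table, and their edges correspond by color. The previous paragraph shows that $f$ takes equal values on corresponding edges, with at most one exception. As $f$ sums to $0$ at both $v$ and $v'$, there is no exception. Hence $\omega(v) = \omega(v')$, contradicting $g \in K_0$.
\end{proof}

\section{Reserving space} \label{SECT SPACE}

In this section $G$ is any countably infinite group and $G \acts (X, \mu)$ is free and ergodic. Our generators will have two parts. A small set is reserved for auxiliary information, which must be readable within a bounded distance. The remainder holds an arbitrary relative generator. We begin with the remainder.

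\begin{lem} \label{LEM LOCATE}
Let $\cF$ be a non-atomic invariant $\sigma$-algebra, and let $\Omega \in \cF$ satisfy $\rh_G(X, \mu) < \mu(\Omega) \cdot \log(k)$. Then there is $\delta : X \rightarrow \Z_k$ which vanishes outside $\Omega$ and satisfies $\salg_G(\delta) \vee \cF = \Borel(X)$.
\end{lem}

\begin{proof}
Split $\Omega$ into two non-null sets $\Omega_1, \Omega_2 \in \cF$. For $h \in G$, let $\tau_h$ be the involution of $\Omega$ which exchanges $x$ and $h \cdot x$ for $x \in \Omega_1 \cap h^{-1} \cdot \Omega_2$ and fixes all other points. Let $\Gamma$ be the group generated by these involutions. It preserves the normalized restriction $\mu_\Omega$ of $\mu$ and the restriction $\cF_\Omega$ of $\cF$. We note:
\begin{quote}
$(\dagger)$ for each $h \in G$, the set $\Omega \cap h^{-1} \cdot \Omega$ has a countable partition into sets in $\cF$, on each of which $h$ coincides with an element of $\Gamma$.
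\end{quote}
Indeed, one involution suffices when $x$ and $h \cdot x$ lie in different sets $\Omega_i$. Otherwise we pass through the other set, using the first element of $G$ which carries $x$ into it. By $(\dagger)$, $\Gamma$ acts ergodically on $\Omega$, and in particular it is infinite.

Choose a generator $\gamma$ with $\sH(\gamma) < \mu(\Omega) \log(k)$. Enumerate $G = \{g_0, g_1, \ldots\}$, and let $Z_i \in \cF$ be the set of $x \in X$ for which $i$ is least with $g_i \cdot x \in \Omega$. Let $\gamma_i$ be the partition of $\Omega$ consisting of $\Omega \setminus g_i \cdot Z_i$ and the sets $g_i \cdot (C \cap Z_i)$, $C \in \gamma$. Since $\sum_i \mu(Z_i) = 1$, almost every point lies in finitely many sets $g_i \cdot Z_i$. So $\gamma' = \bigvee_i \gamma_i$ is countable, and
$$\sH_{\mu_\Omega}(\gamma' | \cF_\Omega) \leq \sum_i \sH_{\mu_\Omega}(\gamma_i | \cF_\Omega) \leq \frac{\sH(\gamma | \{Z_i\}_i)}{\mu(\Omega)} < \log(k).$$
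Set $\cA = \salg_\Gamma(\gamma') \vee \cF_\Omega$. By $(\dagger)$, $\Omega \cap h^{-1} \cdot E \in \cA$ for all $E \in \cA$ and $h \in G$. Therefore, for $g \in G$ and $C \in \gamma$,
$$\Omega \cap g^{-1} \cdot C = \bigcup_i \Omega \cap (g_i g)^{-1} \cdot \big( g_i \cdot (C \cap Z_i) \big) \in \cA.$$
Thus $\cA = \Borel(\Omega)$, and $\rh_\Gamma(\Omega, \mu_\Omega | \cF_\Omega) < \log(k)$.

Theorem \ref{THM SEWARD} gives $\delta : \Omega \rightarrow \Z_k$ with $\salg_\Gamma(\delta) \vee \cF_\Omega = \Borel(\Omega)$. Extend $\delta$ by $0$. The subsets of $\Omega$ in $\salg_G(\delta) \vee \cF$ form a $\sigma$-algebra invariant under every $\tau_h$, so they include all Borel subsets of $\Omega$. The translates of $\Omega$ cover $X$, and the lemma follows.
\end{proof}

The next lemma says that one bit at each point of a non-null set is enough to tell a point apart from countably many competitors.

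\begin{lem} \label{LEM SEP}
Let $\mu(R) > 0$, and let $\theta_n : Y_n \rightarrow X$, $n \in \N$, be Borel maps without fixed points, where $Y_n \subseteq X$. There is $S \subseteq R$ such that, for every $n$ and almost every $x \in Y_n$, infinitely many $g \in G$ satisfy
\begin{equation} \label{EQN SEP}
g \cdot x \in S \quad \text{and} \quad g \cdot \theta_n(x) \notin S.
\end{equation}
In particular, there is $S \subseteq R$ such that $\salg_G(S)$ is free.
\end{lem}

\begin{proof}
Choose a probability measure $\nu$ on $X$ with respect to which $\mu$ and all push-forwards of $\mu|_{Y_n}$ under the maps $g \circ \theta_n$ are absolutely continuous. The subsets of $R$ modulo $\nu$-null sets form a complete metric space under $\nu(S \triangle S')$. Fix $n$, a finite $K \subseteq G$, and $\epsilon > 0$. Say that $S$ \emph{fails} at $x \in Y_n$ if (\ref{EQN SEP}) holds for no $g \notin K$. The sets $S$ which fail on a set of $\mu$-measure less than $\epsilon$ form an open collection. By the Baire category theorem it suffices to show that this collection is dense.

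Fix $S_0 \subseteq R$ and $0 < \eta < 1$, and choose $t$ with $(1 - \eta^2 / 4)^t < \epsilon / 6$. Almost every orbit meets $R$ infinitely often. By freeness, for almost every $x \in Y_n$ we can successively choose $g_1, \ldots, g_t \notin K$ with $g_i \cdot x \in R$ so that the $2t$ points $g_i \cdot x$ and $g_i \cdot \theta_n(x)$ are distinct. Take a finite partition of $X$ so fine that these $2t$ points lie in distinct classes, except for a set of $x$ of measure less than $\epsilon / 6$. Independently for each class $C$, let $S \cap C$ be $R \cap C$ with probability $\eta / 2$, empty with probability $\eta / 2$, and $S_0 \cap C$ otherwise. The expectation of $\nu(S \triangle S_0)$ is at most $\eta$, and the expected measure of the set where $S$ fails is less than $\epsilon / 3$. By Markov's inequality, some outcome has $\nu(S \triangle S_0) \leq 3 \eta$ and fails on a set of measure less than $\epsilon$.

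For the last statement, let the $\theta_n$ be the non-identity elements of $G$.
\end{proof}

Finally we describe the reserved set. It is a union of disjoint blocks $F \cdot v$, $v \in R$. Each block has $n$ writable positions, and the rest of it holds a fixed pattern which identifies $v$. The pattern is a variant of the recognizable sets of Gao, Jackson, and Seward \cite{GJS16}, and the symmetry-breaking element $c$ is taken from \cite[Section 7]{S19}.

\begin{lem} \label{LEM MARK}
For every $\epsilon > 0$ there is a constant $C_\epsilon$ such that for every $n \geq 1$ there are finite sets $Q \subseteq F \subseteq G$, with $|Q| = n$ and $|F| \leq C_\epsilon n$, and a pattern $\pi : F \setminus Q \rightarrow \{0, 1\}$ having the following property.

Let $\cF$ be a free invariant $\sigma$-algebra, and let $R \subseteq X$ be such that the sets $f \cdot R$, $f \in F$, are pairwise disjoint. Then there is $D \in \cF$ with $\mu(D) \leq \epsilon$ such that $1_R$ is a local function of every $\alpha : X \rightarrow \Z_k$, $k \geq 2$, which satisfies
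\begin{equation} \label{EQN MARK}
\alpha = 0 \text{ on } D \setminus F \cdot R, \qquad \alpha(f \cdot v) = \pi(f) \text{ for } v \in R \text{ and } f \in F \setminus Q.
\end{equation}
\end{lem}

\begin{proof}
Fix a finite $T \subseteq G$ with $|T| \geq \max(2, 1 / \epsilon)$, and set $J = T^{-1} T$. Choose $c \notin J^2$. Successively choose $q_1, \ldots, q_n$ with
$$q_i \notin J \cdot (J \cup \{c, q_1, \ldots, q_{i-1}\}) \cup c J.$$
Set $Q = \{q_1, \ldots, q_n\}$, $B = J \cup \{c\} \cup Q$, and $F = J B \cup c J$. Then $|F| \leq |J| (|J| + n + 2)$. Since $J$ is symmetric,
\begin{equation} \label{EQN ISOL}
c J \cap B = \{c\} \qquad \text{and} \qquad J b \cap B = \{b\} \ \text{ for } b \in \{c\} \cup Q.
\end{equation}
Let $\pi$ be $1$ on $J \cup \{c\}$ and $0$ on $F \setminus B$.

In the factor associated to $\cF$, take a maximal Borel set whose translates by $T$ are pairwise disjoint, and let $D$ be its preimage. Then $\mu(D) \leq \epsilon$. By freeness and maximality, $J \cdot x$ meets $D$ for almost every $x$.

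Suppose that $\alpha$ satisfies (\ref{EQN MARK}). We claim that $x \in R$ if and only if $\alpha = 1$ on $(J \cup \{c\}) \cdot x$. One direction is clear. For the other, pick $u \in J$ with $u \cdot x \in D$. As $\alpha(u \cdot x) = 1$, we have $u \cdot x \in B \cdot v$ for some $v \in R$. So $x \in F \cdot v$, and $\alpha(x) = 1$ gives $x = b \cdot v$ with $b \in B$. Now $J b \subseteq F$ and $\alpha = 1$ on $J b \cdot v$, so $J b \subseteq B$. By (\ref{EQN ISOL}) this forces $b \in J$. Then $c b \in F$ and $\alpha(c b \cdot v) = 1$, so $c b \in c J \cap B$. Hence $b = 1_G$.
\end{proof}

\section{The Markov generator theorem} \label{SECT MAIN}

We now combine the three preceding sections. Most of the space will hold a relative generator $\delta$. The reserved blocks will hold a labeled forest, protected by Proposition \ref{PROP RECORD}, whose labels include check sums that detect every finite change of $\delta$.

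\begin{proof}[Proof of Theorem \ref{THM MAIN}]
Choose $r_0 > 0$ and $\epsilon > 0$ with $\rh_G(X, \mu) < r_0 \log(k)$ and $r_0 + 3 \epsilon < r$. Let $C$ be as in Proposition \ref{PROP FOREST}. Let $n$ be large, and let $Q$, $F$, $\pi$ be given by Lemma \ref{LEM MARK}. We place two requirements on $n$ below, and they depend only on $k$, $\epsilon$, $C_\epsilon$, and $C$.

\medskip
\emph{The forest.} Join $x$ to $f^{-1} f' \cdot x$ for distinct $f, f' \in F$. This graph has a Borel proper coloring with $|F|^2$ colors. Subdividing the color classes, we partition $X$ into at most $|F|^2 + |F| / \epsilon$ sets, each of measure at most $\epsilon / |F|$ and each having pairwise disjoint $F$-translates. Our first requirement is that $|F|^2 + |F| / \epsilon \leq n^3$. Proposition \ref{PROP FOREST}, with $m = n^3$, gives a forest $\cT$ on a set $R$ contained in one of these sets, with a range $L$ satisfying $|L| \leq n^{3C}$. Note that $\mu(F \cdot R) \leq \epsilon$.

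Fix an integer $N \geq 1 / \mu(R)$. By Lemma \ref{LEM CELLS}, divide $\cT$ into rooted cells of bounded diameter, each having at least $N$ vertices. Order the vertices $g \cdot t$ of the cell with root $t$ according to a fixed enumeration of $G$. Orient the external edges using a Borel linear order on $X$. By Lemma \ref{LEM SEP}, choose $S \subseteq R$ with $\salg_G(S)$ free.

Define $\rho$ to be $*$ outside $R$. For $v \in R$, let $\rho(v)$ record whether $v \in S$, whether $v$ is a root, and, for each color, whether $v$ has an edge $\{v, s \cdot v\}$ of that color. If it does, $\rho(v)$ also records $s$ and whether the edge is internal, outgoing, or incoming. On $R$ the function $\rho$ takes at most $4 (3|L| + 1)^{48}$ values, regardless of $N$. The $\sigma$-algebra $\cF = \salg_G(\rho)$ is free. Let $D \in \cF$ be given by Lemma \ref{LEM MARK}.

\medskip
\emph{The slots.} Give each external edge $N$ \emph{slots}. Formally, a slot is a triple $(v, j, i)$ where $v$ has an outgoing edge of color $j$ and $1 \leq i \leq N$. We measure sets of slots by the product of $\mu$ and counting measure. The edge measure of $\cT$ is at least $2 \mu(R)$, while the internal edges have measure less than $\mu(R)$. So the slots have total measure at least $N \mu(R) \geq 1$.

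We match points of $X \setminus F \cdot R$ to slots by the usual greedy procedure, as in \cite[Lemma 3.5]{S19}. Enumerate the triples $(g, j, i)$ with $g \in G$. At stage $(g, j, i)$, match each unmatched point $x$ to $(g \cdot x, j, i)$, provided that the latter is an unmatched slot. This matching is injective and preserves measure. Almost every point is eventually matched. Otherwise non-null sets of points and of slots would both remain, and by ergodicity some stage would have matched a non-null part of them.

Stop after finitely many stages, once the set $M$ of matched points has $\mu(M) \geq 1 - 2 \epsilon$. By induction on the stage, the following are local functions of $\rho$: whether $x$ is matched, and at which stage; and whether $(x, j, i)$ is a matched slot, and at which stage.

\medskip
\emph{The generator.} We have $M \setminus D \in \cF$ and $\mu(M \setminus D) \geq 1 - 3 \epsilon > r_0$. Choose $\Omega \in \cF$ with $\Omega \subseteq M \setminus D$ and $\mu(\Omega) = r_0$, and let $\delta$ be given by Lemma \ref{LEM LOCATE}.

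For an external edge $e$ define $b(e) \in \Z_k^N$ as follows. Its $i$-th coordinate is $\delta(x)$ if the $i$-th slot of $e$ is matched to $x$, and is $0$ if that slot is unmatched. For a cell $P$, let $b(P)$ be the sum of $b(e)$ over all external edges meeting $P$. Define $\chi : R \rightarrow \Z_k$ by writing the $N$ coordinates of $b(P)$ on the first $N$ vertices of $P$, and $0$ on the others.

Apply Proposition \ref{PROP RECORD} to $\psi = (\rho, \chi)$ to obtain $\omega : X \rightarrow \Sigma \cup \{*\}$. Since $|L| \leq n^{3C}$, the cardinality of $\Sigma$ is bounded by a polynomial in $n$ which depends only on $k$ and $C$. Our second requirement is that this polynomial be at most $2^n$. So there is an injection $\iota : \Sigma \rightarrow \{0, 1\}^Q$. Define
$$\alpha(x) = \begin{cases}
\pi(f) & \text{if } x = f \cdot v \text{ with } v \in R, \ f \in F \setminus Q, \\
\iota(\omega(v))(q) & \text{if } x = q \cdot v \text{ with } v \in R, \ q \in Q, \\
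\delta(x) & \text{if } x \notin F \cdot R.
\end{cases}$$
Then $\mu(\{\alpha \neq 0\}) \leq r_0 + \epsilon \leq r$. Condition (\ref{EQN MARK}) holds because $\Omega$ is disjoint from $D$. Hence $1_R$, and then $\omega$ and $\rho$, are local functions of $\alpha$. So is $\delta$, which equals $\alpha$ outside $F \cdot R$ and vanishes on $F \cdot R$. Therefore $\salg_G(\alpha) \supseteq \salg_G(\delta) \vee \cF = \Borel(X)$.

\medskip
\emph{The window.} Choose a finite symmetric set $U \supseteq L$ so large that the following hold almost everywhere.
\begin{enumerate}
\item[(a)] The values of $\alpha$ on $U \cdot y$ determine $\omega(y)$.
\item[(b)] The values of $\omega$ on $U \cdot y$ determine whether $y \in M$, and they determine $\alpha(y)$ when $y \notin M$.
\item[(c)] If $t$ is the root of a cell $P$, then $U \cdot t$ contains $P$ and every point matched to a slot of an external edge meeting $P$. The values of $\omega$ on $U \cdot t$ determine the positions, relative to $t$, of the vertices of $P$, of these edges, and of the point matched to each of these slots.
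\end{enumerate}
For (b), note that $\alpha$ vanishes outside $M \cup F \cdot R$. We show that $\alpha$ is boundary-determined with window $U^4$.

Fix $x, x' \in X$ and a finite $K \subseteq G$ such that $\alpha$ agrees on $U^4 K \setminus K$. If $g \in U^3 K \setminus U K$, then $U g \subseteq U^4 K \setminus K$. So by (a), $\omega$ agrees on $U^3 K \setminus U K$. Since $\omega$ is boundary-determined with window $L \subseteq U$, it also agrees on $U K$. Thus $\omega$ agrees on all of $U^3 K$.

Let $K_0$ be the set of $g \in K$ with $\alpha(g \cdot x) \neq \alpha(g \cdot x')$, and suppose that it is non-empty. By (b), $K_0 \cdot x \subseteq M$. Call an external edge \emph{altered} if one of its slots is matched to a point of $K_0 \cdot x$. The altered edges form a finite non-empty set of edges in the acyclic graph obtained by contracting the cells. So some cell $P$ meets exactly one altered edge $e$. By (c), its root is $h \cdot x$ for some $h \in U K$.

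Now $\omega$ agrees on $U h \subseteq U^2 K$. So $h \cdot x'$ is the root of a cell $P'$, and by (c) the vectors $b(P)$ and $b(P')$ are computed by the same formula from the values of $\alpha$ on $U h \cdot x$ and on $U h \cdot x'$, respectively. These values differ exactly at the positions in $K_0 \cap U h$. Hence every external edge at $P$ other than $e$ makes the same contribution as its counterpart at $P'$. The contribution of $e$ is different, because distinct slots of $e$ occupy distinct coordinates. Therefore $b(P) \neq b(P')$. But these vectors are written on $P$ and $P'$ by $\chi$, and $\chi$ agrees on $U h$ because $\omega$ does. This contradiction shows that $K_0$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{INTRO MARKOV}]
By Theorem \ref{THM MAIN} with $r = 1$, it is enough to find a free action of $\FF_2$ inside the orbits. This is immediate if $G$ contains $\FF_2$. Suppose instead that $G$ is non-amenable and $\rh_G(X, \mu) > 0$. Seward \cite{S20} proved that every free ergodic action of positive Rokhlin entropy factors onto a non-trivial Bernoulli shift. Bowen \cite{B19}, strengthening a theorem of Gaboriau and Lyons \cite{GL09}, proved that every non-trivial Bernoulli shift over a non-amenable group contains a free action of $\FF_2$. The factor map is bijective on almost every orbit, so this action of $\FF_2$ lifts to $X$.
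\end{proof}

\begin{proof}[Proof of Corollary \ref{INTRO COR}]
(i). Fix $h > \rh_G(X, \mu)$. For large $k$ apply Theorem \ref{THM MAIN} with $r = h / \log(k) \leq 1/2$. The resulting generator has $\sH(\alpha) \leq \sH(r, 1 - r) + h$, and $\sH(r, 1 - r) \rightarrow 0$ as $k \rightarrow \infty$.

(ii). We use the Cayley graph with edges $\{g, sg\}$, $s \in S$. Let $\alpha$ be a boundary-determined generator whose window is a ball $W$ about $1_G$, and set $\beta(x) = (\alpha(w \cdot x))_{w \in W}$. Suppose that $\beta$ agrees on $SK \setminus K$. Then $\alpha$ agrees on $E = W (SK \setminus K)$. Every path from $K$ to its complement meets $SK \setminus K$, so $WK \setminus K \subseteq E$. Setting $K' = K \setminus E$, we get $W K' \setminus K' \subseteq E$. So $\alpha$ agrees on $K'$, and hence on $WK \subseteq K' \cup E$. Thus $\beta$ agrees on $K$, and $\beta$ is boundary-determined with window $S$.
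\end{proof}

\section{Generators with full tail} \label{SECT TAIL}

When no bounded window is required, the forest can be replaced by Lemma \ref{LEM SEP}, and the argument applies to every group.

\begin{proof}[Proof of Theorem \ref{INTRO TAIL}]
Choose $\epsilon > 0$ with $\rh_G(X, \mu) < (1 - 2 \epsilon) \log(k)$. Let $Q = \{q_1, q_2\}$, $F$, and $\pi$ be given by Lemma \ref{LEM MARK} with $n = 2$. Choose a non-null set $R$ with pairwise disjoint $F$-translates and with $\mu(F \cdot R) \leq \epsilon$. By Lemma \ref{LEM SEP} there is $S_1 \subseteq R$ such that $\cF = \salg_G(R, S_1)$ is free. Let $D \in \cF$ be given by Lemma \ref{LEM MARK}, and let $\delta$ be given by Lemma \ref{LEM LOCATE} for $\Omega = X \setminus (D \cup F \cdot R)$.

For $S \subseteq R$ define $\alpha_S$ to be $\delta$ outside $F \cdot R$, and for $v \in R$ set
$$\alpha_S(q_1 \cdot v) = 1_{S_1}(v), \qquad \alpha_S(q_2 \cdot v) = 1_S(v), \qquad \alpha_S(f \cdot v) = \pi(f) \quad (f \in F \setminus Q).$$
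By Lemma \ref{LEM MARK}, each of $1_R$, $1_{S_1}$, $1_S$, $\delta$, and $\alpha_\varnothing$ is a local function of $\alpha_S$. In particular every $\alpha_S$ is a generator.

Call $(\beta(g \cdot x))_{g \in G}$ the \emph{$\beta$-name} of $x$. We may assume that distinct points have distinct $\alpha_\varnothing$-names. Given a finite $K \subseteq G$ and distinct $p, p' \in \Z_k^K$, consider the partial map which takes a point whose $\alpha_\varnothing$-name shows $p$ on $K$ to the point, if there is one, whose name is obtained by replacing $p$ with $p'$. This gives countably many Borel maps $\theta_n$ without fixed points. Let $S \subseteq R$ be given by Lemma \ref{LEM SEP} for these maps.

Let $x \neq x'$ belong to an invariant conull set on which the conclusion of that lemma and the above local descriptions hold. Suppose that their $\alpha_S$-names differ in only finitely many places. By locality, the same is true of their $\alpha_\varnothing$-names and of their $1_S$-names. The first fact gives $x' = \theta_n(x)$ for some $n$, and then the second contradicts the choice of $S$. So for every finite $K$, the restriction of the $\alpha_S$-name to $G \setminus K$ separates the points of a conull set. That is, $\alpha_S^{G \setminus K} = \Borel(X)$.
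\end{proof}

\section{Markov generators and amenable groups} \label{SECT AMEN}

Let $G$ be a countably infinite amenable group. In this section entropy means Kolmogorov--Sinai entropy, which equals Rokhlin entropy for free ergodic actions \cite{ST16}. We write $\sI$ for mutual information. Our obstruction is of the slow entropy type introduced by Katok and Thouvenot \cite{KT97}: a finite window of a Markov random field contains at most a boundary's worth of information about any factor of zero entropy.

\begin{lem} \label{LEM INFO}
Let $\alpha$ be a Markov generator with window $W$ for an ergodic action of $G$, and let $\cF$ be the $\sigma$-algebra of a factor of zero entropy. Then $\sI(\alpha^K ; \cF) \leq |WK \setminus K| \cdot \sH(\alpha)$ for every finite $K \subseteq G$.
\end{lem}

\begin{proof}
Let $h$ be the entropy of the action. By the Abramov--Rokhlin formula \cite{WZ92}, the entropy relative to $\cF$ is also $h$. This relative entropy is $\inf_K \sH(\alpha^K | \cF) / |K|$, so $\sH(\alpha^K | \cF) \geq |K| h$.

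Let $E \subseteq G$ be finite and order it arbitrarily. For $u \in E$, let $h_u$ be the entropy of the coordinate at $u$ conditioned on the earlier coordinates in $E$. If $K g \subseteq E$, then the chain rule gives
$$\sH(\alpha^K | \alpha^{G \setminus K}) = \sH(\alpha^{Kg} | \alpha^{G \setminus Kg}) \leq \sum_{u \in K g} h_u.$$
Each $u$ lies in at most $|K|$ of the sets $Kg$, and $\sum_u h_u = \sH(\alpha^E)$. Summing over $g$ and letting $E$ run through a F{\o}lner sequence, we get $\sH(\alpha^K | \alpha^{G \setminus K}) \leq |K| h$. By the Markov property,
$$\sH(\alpha^K) \leq \sH(\alpha^K | \alpha^{WK \setminus K}) + \sH(\alpha^{WK \setminus K}) \leq |K| h + |WK \setminus K| \cdot \sH(\alpha).$$
Now subtract the lower bound on $\sH(\alpha^K | \cF)$.
\end{proof}

Fix finite sets $L_n$ increasing to $G$, and non-empty finite sets $F_n$ with $|L_n F_n \setminus F_n| \leq |F_n| / n^2$. For a shift-invariant probability measure $\nu$ on $\{0, 1\}^G$, let $I_n(\nu)$ be the minimum of $\sI(\xi ; \eta)$ over pairs of random elements of $\{0, 1\}^{F_n}$ such that $\xi$ is distributed as the marginal of $\nu$ and the expected number of coordinates where $\xi$ and $\eta$ differ is at most $|F_n| / 4$. By compactness, $I_n$ is lower semicontinuous in the weak$^*$ topology.

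The following lemma says that entropy can vanish slowly. Veprev \cite{Ve24} proved a similar statement for scaling entropy, also by a category argument.

\begin{lem} \label{LEM SLOW}
There is an ergodic shift-invariant measure $\nu$ on $\{0, 1\}^G$ of zero entropy such that $I_n(\nu) > |F_n| / n$ for infinitely many $n$.
\end{lem}

\begin{proof}
Let $\cM$ be the compact space of shift-invariant probability measures which are also invariant under the flip exchanging $0$ and $1$. Each of the three required properties defines a $G_\delta$ subset of $\cM$; for entropy this follows from upper semicontinuity. By the Baire category theorem, it suffices to approximate a given $\nu \in \cM$ in two ways: by measures of arbitrarily small entropy, and by ergodic measures with $\inf_n I_n / |F_n| > 0$.

Fix a finite $L \subseteq G$ and $\epsilon > 0$, and let $Z$ be a non-trivial Bernoulli shift of entropy less than $\epsilon$. By the Ornstein--Weiss theorem \cite{OW80} its orbit relation is hyperfinite. So there is a Borel subrelation, with classes of size at most some $m$, such that $L \cdot z$ lies in the class of $z$ with probability greater than $1 - \epsilon$. Fix a Borel transversal. The class of a point $t$ of the transversal is $E \cdot t$ for a unique finite $E \subseteq G$, which we call its shape.

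For the first approximation, divide the transversal points of each shape $E$ into sets whose measures are proportional to the marginal of $\nu$ on $\{0, 1\}^E$, and label their classes by the corresponding patterns. This defines a function $Z \rightarrow \{0, 1\}$. The law of the associated field has entropy less than $\epsilon$, and its marginal on $L$ is within $\epsilon$ of that of $\nu$ in total variation. Averaging it with its flip gives an element of $\cM$ with the same two properties.

For the second approximation, label the classes in the orbit of $z$ independently, each according to the marginal of $\nu$ on its shape. The law $\nu'$ of the resulting field lies in $\cM$ and again has marginal on $L$ within $\epsilon$ of that of $\nu$. It is a factor of the Bernoulli shift $Z \times [0, 1]^G$, so it is ergodic. Let $(\xi, \eta)$ be a pair as in the definition of $I_n(\nu')$. Let $\zeta$ record $z$ together with the pattern on every class up to flipping, and take $\zeta$ to be conditionally independent of $\eta$ given $\xi$. Given $\zeta$, the vector $\xi$ amounts to one independent fair bit for each class meeting $F_n \cdot z$. Write $p_u$ for the probability that $\xi_u \neq \eta_u$. By Fano's inequality,
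$$\sI(\xi ; \eta) \geq \sI(\xi ; \eta | \zeta) \geq \frac{1}{m} \sum_{u \in F_n} \sI(\xi_u ; \eta | \zeta) \geq \frac{1}{m} \sum_{u \in F_n} \big( \log(2) - \sH(p_u, 1 - p_u) \big).$$
The average of the $p_u$ is at most $1/4$. By concavity, $I_n(\nu') / |F_n| \geq (\log(2) - \sH(1/4, 3/4)) / m > 0$ for all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{INTRO AMEN}]
Let $\nu$ be given by Lemma \ref{LEM SLOW}. Let $G \acts (X, \mu)$ be an ergodic joining of $(\{0, 1\}^G, \nu)$ with a free ergodic action of entropy $h$. It is free and has entropy $h$. Let $\xi : X \rightarrow \{0, 1\}$ be the coordinate at $1_G$ of the first factor, and set $\cF = \salg_G(\xi)$.

Suppose that $\alpha$ is a Markov generator with window $W$. There are a finite set $L \ni 1_G$ and an $\alpha^L$-measurable function $\eta : X \rightarrow \{0, 1\}$ with $\mu(\{\xi \neq \eta\}) \leq 1/4$. Once $n$ is so large that $W L \subseteq L_n$, Lemma \ref{LEM INFO} gives
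$$I_n(\nu) \leq \sI(\xi^{F_n} ; \eta^{F_n}) \leq \sI(\alpha^{L F_n} ; \cF) \leq |W L F_n \setminus F_n| \cdot \sH(\alpha) \leq \frac{\sH(\alpha)}{n^2} \cdot |F_n|.$$
This contradicts the choice of $\nu$. The second statement of the theorem now follows from Theorem \ref{INTRO MARKOV}.
\end{proof}

\end{document}
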